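\documentclass[11pt,leqno]{article}
\usepackage{a4wide,amssymb,amsthm,amsmath,enumerate}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\bb}{{\bf b}}
\newcommand{\bk}{{\bf k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bs}{[\![}
\newcommand{\js}{]\!]}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}

\begin{document}
\title{Locally analytic representations of $\GL_n$ and $(\varphi,\Gamma)$-modules over noncommutative Robba rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
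For any $n$ and any finite extension $F$ of $\Qp$ we construct an exact functor from a Serre subcategory of the admissible locally analytic representations of $\GL_n(F)$ to $(\varphi,\Gamma)$-modules over a noncommutative multivariable Robba ring. The subcategory contains all principal series, and the locally analytic vectors of every admissible unitary Banach space representation with an infinitesimal character. A principal series gives a module of rank one. A Banach space representation gives a finite projective \'etale module, whose overconvergent model is determined, after inverting $p$, by the locally analytic vectors. For $\GL_2(\Qp)$ we recover Colmez's Montr\'eal functor.
\end{abstract}

\section{Introduction}

The $p$-adic local Langlands correspondence for $\GL_2(\Qp)$ is built out of $(\varphi,\Gamma)$-modules, and much of its strength lies in the possibility of changing their coefficient ring. Colmez's Montr\'eal functor \cite{Co1} attaches to an absolutely irreducible admissible unitary Banach space representation $\Pi$ an \'etale $(\varphi,\Gamma)$-module of finite rank over Fontaine's ring. This module is overconvergent \cite{CC}, so it gives a module $D_{rig}$ over the Robba ring, and $D_{rig}$ governs the space $\Pi^{an}$ of locally analytic vectors. Triangulations of $D_{rig}$ correspond to principal series in $\Pi^{an}$ \cite{Co2,LXZ}, and the Sen weights of $D_{rig}$ give the infinitesimal character of $\Pi^{an}$ \cite{Do}.

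For other groups most of the existing constructions concern torsion representations. Schneider and Vign\'eras \cite{SV}, Breuil \cite{Br} and Z\'abr\'adi \cite{Z2} generalised the Montr\'eal functor to split reductive groups, with values that need not a priori have finite rank. For $\GL_2$ over an unramified field, Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS} obtain a multivariable module of finite rank from suitable mod $p$ representations, by microlocalising the dual and passing to the largest \'etale quotient. Overconvergence on the Galois side of that theory is studied by Du \cite{Du}. To a locally analytic representation Breuil and Ding \cite{BD} attach, for each simple root, a functor on a category of $(\varphi,\Gamma)$-modules over the Robba ring. Finally, Z\'abr\'adi \cite{Z1} constructed noncommutative overconvergent and Robba rings from the unipotent radical of a Borel subgroup, expecting that such rings would be needed in higher rank, in particular for the locally analytic vectors. No modules over them are attached to representations there.

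The purpose of this paper is to attach such modules to representations of $G=\GL_n(F)$, where $n\geq2$, the prime $p$ and the finite extension $F/\Qp$ are arbitrary. We work with rings $\cR^{int}\subset\cR$ of the kind introduced in \cite{Z1}. They are microlocalisations of the Iwasawa algebra and of the distribution algebra of the group $N_0$ of integral upper unipotent matrices. Instead of one variable we invert a discriminant in the variables of the simple roots. The rings carry an action of the maximal compact subgroup $\Gamma$ of the diagonal torus, and a Frobenius $\varphi$ induced by $t=\mathrm{diag}(p^{n-1},\dots,p,1)$. In Theorem \ref{functor} we construct an \emph{exact} contravariant functor $\cD_{rig}$ from a Serre subcategory $\mathcal{C}$ of the admissible locally $\Qp$-analytic representations of $G$ to coherent $(\varphi,\Gamma)$-modules over $\cR$. Our main results are the following.
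\begin{enumerate}[$(i)$]
\item Let $\Pi$ be an admissible unitary Banach space representation of $G$ such that $\Pi^{an}$ has an infinitesimal character. Then $\Pi^{an}$ lies in $\mathcal{C}$, and
\[
\cD_{rig}(\Pi^{an})\cong\cR\otimes_{\cR^{int}}\cD^\dagger(\Pi^\circ)
\]
for a finite projective \'etale $(\varphi,\Gamma)$-module $\cD^\dagger(\Pi^\circ)$ attached to an invariant unit ball $\Pi^\circ$ (Theorem \ref{banach}). The module $\cD^\dagger(\Pi^\circ)[1/p]$ depends functorially on $\Pi^{an}$ alone (Corollary \ref{determined}).
\item The principal series of any locally analytic character $\delta$ lies in $\mathcal{C}$ and is sent to the rank one module $\cR(\delta^{-1})$ (Proposition \ref{ps}). This gives slope inequalities for the principal series occurring in $\Pi^{an}$ (Corollary \ref{slopes}).
\item The Sen weights in the direction of the $i$-th simple root are sums of $i$ of the parameters of the infinitesimal character, as for an $i$-th exterior power (Proposition \ref{sen}).
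\item For $\GL_2(\Qp)$ the rings are the classical ones, and $\cD^\dagger(\Pi^\circ)$ is an overconvergent model of Colmez's module (Proposition \ref{colmez}).
\end{enumerate}
The hypothesis in $(i)$ holds for the Hecke eigenspaces in completed cohomology treated in \cite{DPS}. No genericity assumption is made.

The rings are constructed in section \ref{rings}. By filtering the coefficient field suitably we present the ring of a closed annulus as an ordinary algebraic microlocalisation, which makes exactness formal. In section \ref{micro} we microlocalise the dual of a representation, as is done modulo $p$ in \cite{BHHMS}. The element $t^{-1}$ induces an operator $\psi$, and the key point (Proposition \ref{surj}) is that its linearisation is surjective as soon as the microlocalisation is finitely generated over the ring of $N_0$. Finite generation is proved in section \ref{cases}. There we use the principal symbols of the centre of the enveloping algebra, a method which goes back to Ardakov and Wadsley \cite{AW} and which Sorgdrager \cite{So} developed for $\GL_2$. For $\GL_n$ it shows that the characteristic variety consists of pencils of nilpotent matrices, and such pencils turn out to be rigid when they are in Hessenberg form. We do not prove that our modules come from $n$-dimensional Galois representations; see section \ref{towards}.

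\section{Noncommutative overconvergent and Robba rings}\label{rings}

Let $o_F$, $\varpi_F$, $\kappa_F$ and $e$ be the ring of integers, a uniformiser, the residue field and the ramification index of $F$, and let $\val_F(\varpi_F)=1$. The coefficient field $K$ is a finite extension of $\Qp$ containing all conjugates of $F$. We write $o$, $\varpi$, $\kappa$ for its ring of integers, a uniformiser and its residue field, and normalise $\val(p)=1$. Let $T$, $N$ and $\overline B$ be the groups of diagonal, upper unipotent and lower triangular matrices in $G$. Put $N_0=N(o_F)$ and $\Gamma=T(o_F)$. We regard $\fg=M_n(F)$ as a Lie algebra over $\Qp$, with matrix units $E_{ij}$.

\subsection{Filtered rings}

In this paper a filtered ring $A$ is separated and complete for an exhaustive descending filtration indexed by a discrete subgroup of $\mathbb{Q}$, and $\gr A$ is commutative and noetherian. We write $v$ for the valuation defining a filtration. A map $f$ is \emph{bounded} if $v(f(x))-v(x)$ is bounded below. We use the following standard facts (\cite{LvO}, and \S1 of \cite{ST}).
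\begin{enumerate}[$(F1)$]
\item The ring $A$ is noetherian. Finitely generated modules are complete for their good filtrations, their submodules are closed, and linear maps between them are bounded. Generators, resp.\ a basis, of the graded module of a complete filtered module lift to topological generators, resp.\ to an orthogonal topological basis.
\item A filtered homomorphism $A\to A'$ which is flat on graded rings is flat, and then $\gr(A'\otimes_AM)=\gr A'\otimes_{\gr A}\gr M$ for any $M$ with a good filtration.
\item For homogeneous $\Delta\in\gr A$ there is a filtered ring $A_\Delta$, the \emph{microlocalisation}, with $\gr A_\Delta=(\gr A)[1/\Delta]$. It is universal for filtered homomorphisms that make $\Delta$ invertible in the graded ring. If $\tilde\Delta$ lifts $\Delta$, then $\bigcup_a\tilde\Delta^{-a}A$ is dense in $A_\Delta$.
\end{enumerate}

An \emph{interval} is a set $I$ of the form $[s,s']$, $[s,\infty]$ or $\{\infty\}$, with $0<s\leq s'$ rational. Those of the first kind are called finite. To $I$ we attach a filtered ring $K^I$. If $I=[s,s']$, it is $K$ with
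\[
v(c)=\min(s\,\val(c),\,s'\,\val(c))\ .
\]
If $I=[s,\infty]$, it is $o$ with $v=s\,\val$, and if $I=\{\infty\}$, it is $\kappa$ with the trivial filtration. The graded rings are $\kappa[\pi,\pi']/(\pi\pi')$ (or $\kappa[\pi^{\pm1}]$ if $s=s'$), $\kappa[\pi]$ and $\kappa$, where $\pi$ and $\pi'$ are the symbols of $\varpi$ and $\varpi^{-1}$. For $I'\subseteq I$ there is a filtered map $K^I\to K^{I'}$.

Let $U$ be a pro-$p$ group with elements $g_1,\dots,g_d$ such that $(a_\mu)\mapsto\prod g_\mu^{a_\mu}$ is a homeomorphism $\Zp^d\to U$. Put $b_\mu=[g_\mu]-1$, so that $o\bs U\js$ consists of the series $\sum c_\bk\bb^\bk$ with $c_\bk\in o$. Given positive rational numbers $\omega_\mu$, put $\omega(\prod g_\mu^{a_\mu})=\min_\mu\omega_\mu/|a_\mu|$. Let $D^I(U)$ be the set of series $\sum c_\bk\bb^\bk$ with $c_\bk\in K^I$ and $v(c_\bk)+\sum k_\mu\omega_\mu\to\infty$, and let the valuation of such a series be the minimum of these numbers.

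\begin{lem}\label{gauss}
Assume that $\omega(g_\mu^{-1}g_{\mu'}^{-1}g_\mu g_{\mu'})>\omega_\mu+\omega_{\mu'}$ for all $\mu,\mu'$, and that $\min I>2\max\omega_\mu$. Then the group law makes $D^I(U)$ a filtered ring, and $\gr D^I(U)$ is the polynomial ring over $\gr K^I$ on the symbols of the $b_\mu$. If $\omega(g)<\min I$, then $v([g]-1)=\omega(g)$.
\end{lem}
\begin{proof}
Since $(1+b)^{p^a}\equiv1+b^{p^a}\pmod p$, we have $v([g]-1)\geq\min(\omega(g),\min I)$, and the last assertion holds. Suppose first that $I=[s,\infty]$. Let $\Phi^x\subseteq o\bs U\js$ be the closed span of all words $c\,b_{\mu_1}\cdots b_{\mu_l}$ with $s\,\val(c)+\sum\omega_{\mu_i}\geq x$. This is a ring filtration which tends to zero in the compact topology, and by hypothesis the $b_\mu$ commute in its graded ring. By successive approximation every element of $\Phi^x$ is a series in ordered monomials of valuation at least $x$. So $\Phi^x=\{v\geq x\}$, and $\bb^\bk\bb^{\bk'}-\bb^{\bk+\bk'}$ has larger valuation than $\bb^{\bk+\bk'}$. This estimate on the structure constants persists under $K^{[s,\infty]}\to K^I$ for $I\subseteq[s,\infty]$, which gives the other cases.
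\end{proof}

\subsection{Weighted distribution algebras}

Fix a function $\nu\colon\mathbb{Z}\to\mathbb{Q}_{>0}$ with $\nu(0)=1$ and $\nu(h+e)=p\nu(h)$, such that the differences $\nu(h+1)-\nu(h)$ are positive and strictly increasing. Close rational approximations to $p^{h/e}$ will do. A \emph{weight} is a function on $\fg$ of the form
\[
w(Y)=\min_{i,j}c_{ij}\,\nu(\val_F(Y_{ij}))\ ,\qquad c_{ij}\in\mathbb{Q}_{>0}\ .
\]
For an integer $r\geq1$ let $w_r$ be the weight with $c_{ij}=r^{j-i-1}$ for $j>i$ and $c_{ij}=1$ for $j\leq i$. As $c_{ij}$ is a nondecreasing function of $j-i$, the weight $w_r$ is invariant under conjugation by $N_0\Gamma$. The weight $w_1$ is invariant under $\GL_n(o_F)$.

Let $\zeta$ run through a $\Zp$-basis of the Witt ring $W(\kappa_F)$, with dual basis $\zeta^*$ for the trace form. The elements $y=\zeta\varpi_F^h$ with $0\leq h<e$ form a basis of $o_F$. Given a weight $w$ and a lattice $L=\bigoplus p^{a_{ij}}o_FE_{ij}$, let $Y_\mu$ run through the $p^{a_{ij}}yE_{ij}$ and put
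\[
H=\exp(p^mL)\ ,\qquad g_\mu=\exp(p^mY_\mu)\ ,\qquad\omega_\mu=p^mw(Y_\mu)\ .
\]
Each argument below involves finitely many weights and lattices. \emph{We always take $m$ large in terms of these, and then $\min I$ large in terms of $m$.} A statement holds \emph{for large $(r,I)$} if it holds whenever $r\geq r_0$ and $\min I\geq s_0(r)$, for some $r_0$ and some function $s_0$.

For large $m$ the group $H$ is uniform \cite{DDMS} and $H/H^{p^{m-c}}$ is abelian, with $c$ independent of $m$. So Lemma \ref{gauss} applies and gives a filtered ring $D^I_w(H)$. Moreover, the coordinates of $\exp(p^m\sum a_\mu Y_\mu)$ are congruent to the $a_\mu$ modulo $p^{m-c}$. Hence for $Y\in L$, with $w(Y)$ below any bound fixed in advance,
\begin{equation}\label{symbol}
v([\exp(p^mY)]-1)=p^mw(Y)\ ,
\end{equation}
and the symbol is the sum of the symbols belonging to the entries of $Y$ of least weight. In particular, an element of $G$ preserving $w$ and $L$ acts on $D^I_w(H)$ by a filtered automorphism.

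\begin{lem}\label{flat}
For finite $I$, the functor $D^I_w(H)\otimes_{D(H,K)}-$ is exact on coadmissible modules over the distribution algebra $D(H,K)$, and takes them to finitely generated modules.
\end{lem}
\begin{proof}
We follow the proof of Theorem 4.9 in \cite{ST}. As a ring, $D_w^{[s,s']}(H)$ equals $D^{\{s'\}}_w(H)$. Choose $\rho\in p^{\mathbb{Q}}$ close to $1$ with $p^{-\omega_\mu/s'}<\rho<1$ for all $\mu$. Let $D_\rho$ be the Banach completion of $D(H,K)$ in which each $b_\mu$ has norm $\rho$. The lemma holds for $D_\rho$ in place of $D^I_w(H)$, since these algebras define the Fr\'echet--Stein structure. Let $A$ be the ring of all series with $|c_\bk|\rho^{|\bk|}\leq1$. By Lemma 4.8 in \cite{ST}, $A[1/p]$ is flat over $D_\rho$. The ring $A$ is a complete subring of $D^{\{s'\}}_w(H)$. Its graded ring is spanned by the monomials in a rational polyhedral cone, hence is noetherian, and inverting $\pi$ in it gives $\gr D^{\{s'\}}_w(H)$. Now apply $(F2)$.
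\end{proof}

\subsection{The rings attached to $N_0$}

Let $r\geq2p$. Lemma \ref{gauss} also applies to $N_0$, with the generators $1+yE_{ij}$ ($i<j$) grouped by roots, and $\omega(1+yE_{ij})=w_r(yE_{ij})$. Indeed, the commutator of $1+yE_{ij}$ and $1+y'E_{jl}$ has $\omega\geq r^{l-i-1}$, while each of the two generators has $\omega<pr^{l-i-2}$. Denote the resulting ring by $D^I_r(N_0)$, and the symbol of $[1+yE_{ij}]-1$ by $X(y,i,j)$. For all $i,j$ we write $X(y,i,j)^{p^m}$ for the symbol of $[\exp(p^myE_{ij})]-1$ in the rings $D^I_w(H)$. The two notations agree on $N\cap H$.

For $\sigma\colon\kappa_F\hookrightarrow\kappa$, $0\leq h<e$ and $a\geq0$ define $n\times n$ matrices
\[
X_{h+ea,\sigma}=\Bigl(\sum_\zeta\sigma(\zeta^*)\,X(\zeta\varpi_F^h,i,j)^{p^a}\Bigr)_{i,j}\ .
\]
If $X^{(p)}$ denotes the matrix of $p$-th powers of the entries of $X$, and $\sigma^p(c)=\sigma(c)^p$, then
\begin{equation}\label{frob}
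X_{h,\sigma}^{(p)}=X_{h+e,\sigma^p}\qquad(h\geq0)\ .
\end{equation}
For $c\in o_F^\times$ and $0\leq h<e$, the symbol belonging to $c\varpi_F^hE_{ij}$ is
\begin{equation}\label{linear}
\sum_\sigma\sigma(c)\,(X_{h,\sigma})_{ij}\ .
\end{equation}
Write $x_{i,h,\sigma}=(X_{h,\sigma})_{i,i+1}$, and call the $X(y,i,j)$ with $j>i+1$ the \emph{$z$-variables}. The element we invert is
\[
\Delta=\prod_{0\leq h<e}\ \prod_\sigma\Bigl(\prod_ix_{i,h,\sigma}\prod_{i<j}(x_{i,h,\sigma}x_{j,h+1,\sigma}-x_{j,h,\sigma}x_{i,h+1,\sigma})\Bigr)\ ,
\]
where $1\leq i,j\leq n-1$. It is homogeneous, $N_0$ fixes it, and $\Gamma$ multiplies it by scalars. Put
\[
\cB^I_r=D^I_r(N_0)_\Delta\ ,\qquad\cR^{int}=\varinjlim_{r,s}\cB_r^{[s,\infty]}\ ,\qquad\cR=\varinjlim_{r,s}\ \varprojlim_{s'}\cB_r^{[s,s']}\ .
\]
As $r$ grows, the $z$-variables are confined to smaller and smaller discs. This limit is the device by which \cite{Z1} makes $\varphi$ \'etale. For $n=2$ there is no dependence on $r$, and for $\GL_2(\Qp)$ we get the usual rings $\mathcal{O}_{\mathcal{E}}^\dagger$ and $\cR$.

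Let $N_1\subset N_0$ be the subgroup of matrices with zero superdiagonal. The same construction for $N_0/N_1\cong o_F^{n-1}$ gives commutative quotients $\cB^{I,ab}$ of the $\cB^I_r$, and a commutative Robba ring $\cR^{ab}$. For $N_H=N\cap H$ we get subrings $\cB^I_r(N_H)$ by inverting a $p$-power of $\Delta$.

\begin{lem}\label{phiring}
Put $N'=tN_0t^{-1}$. For $\min I$ large, conjugation by $t$ extends to a homomorphism $\varphi\colon\cB^I_{pr}\to\cB^{pI}_r$ which multiplies valuations by $p$, and
\[
\cB^{pI}_r=\bigoplus_{u\in N_0/N'}u\,\varphi(\cB^I_{pr})\ ,\qquad\cB^I_r=\bigoplus_{u\in N_0/N_H}u\,\cB^I_r(N_H)\ .
\]
\end{lem}
\begin{proof}
Conjugation raises $1+yE_{ij}$ to the power $p^{j-i}$, and $p^{j-i}r^{j-i-1}=p\,(pr)^{j-i-1}$. On symbols it sends $X(y,i,j)$ to $X(y,i,j)^{p^{j-i}}$, and $\Delta$ to $\Delta^p$ by \eqref{frob}. So $\varphi$ extends. By $(F1)$, the monomials $\bb^\bk$ whose exponents at $(i,j)$ are less than $p^{j-i}$ form a basis of $\cB^{pI}_r$ over $\varphi(\cB^I_{pr})$, and also of $o\bs N_0\js$ over $o\bs N'\js$. This gives the first decomposition. The second is proved in the same way.
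\end{proof}

Composing with $\cB^I_r\to\cB^I_{pr}$, we obtain endomorphisms $\varphi$ of $\cR^{int}$ and $\cR$ commuting with $\Gamma$.

\begin{df}
A \emph{coherent $(\varphi,\Gamma)$-module over $\cR$} is a family of finitely generated $\cB^I_r$-modules $D^I_r$ with semilinear $\Gamma$-actions, given for large $(r,I)$ with $I$ finite, together with compatible $\Gamma$-equivariant isomorphisms
\[
\cB^{I'}_{r'}\otimes_{\cB^I_r}D^I_r\cong D^{I'}_{r'}\quad(r'\geq r,\ I'\subseteq I)\ ,\qquad1\otimes\varphi\colon\cB^{pI}_r\otimes_\varphi D^I_{pr}\cong D^{pI}_r\ .
\]
Morphisms and exactness are understood termwise, for large $(r,I)$. An \emph{\'etale $(\varphi,\Gamma)$-module over $\cR^{int}$} is a finite projective module $P$ with commuting semilinear actions of $\varphi$ and $\Gamma$ such that $1\otimes\varphi\colon\cR^{int}\otimes_\varphi P\to P$ is bijective.
\end{df}

A finite projective $(\varphi,\Gamma)$-module over $\cR$, such as $\cR\otimes P$, defines a coherent one, with the same morphisms. For a character $\delta$ of $T$, let $\cR(\delta)$ be the free module with one generator on which $\varphi$ acts by $\delta(t)$ and $\Gamma$ by $\delta$. The next lemma is proved as for the usual Robba ring (compare \S1.2 of \cite{Ke}).

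\begin{lem}\label{bounded}
Let $P_1,P_2$ be \'etale over $\cR^{int}$, let $\lambda\in K^\times$, and let $f\colon\cR\otimes P_1\to\cR\otimes P_2$ be linear with $f\varphi=\lambda\varphi f$. If $\val(\lambda)>0$ then $f=0$. If $\val(\lambda)=0$ then $f(P_1)\subseteq P_2[1/p]$. The same holds over $\cR^{ab}$.
\end{lem}
\begin{proof}
Choose elements $\beta_l$ of the form $\tilde\Delta^{-a}\bb^\bk$ whose symbols form a $\kappa$-basis of $\gr\cB_r^{\{\infty\}}$. They are an orthogonal basis of $\cB^I_r$ over $K^I$ for all $I$ with $\min I$ large, and $v(\beta_l)$ does not depend on $I$. Write $v_s$ for the valuation of $\cB^{\{s\}}_r$. Realising the $P_i$ as summands of free modules, we regard $f$ as a matrix over $\varprojlim_{s'}\cB_r^{[s_0,s']}$ with $f=\lambda Q\varphi(f)Q'$, where $Q,Q'$ are matrices over $\cB_r^{[s_0,\infty]}$. So there is a constant $C$ such that, for $s\geq s_0$,
\[
\frac{v_{ps}(f)}{ps}\geq\frac{v_s(f)}{s}+\val(\lambda)-\frac Cs\ .
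\]
If $\sum c_l\beta_l$ is an entry of $f$, then $\val(c_l)\geq(v_s(f)-v(\beta_l))/s$. Let $s=p^as_0\to\infty$. In the first case all $c_l$ vanish. In the second they are bounded, so the entry lies in $\cB_r^{[s_0,\infty]}[1/p]$.
\end{proof}

\section{Microlocalisation of representations}\label{micro}

\subsection{The construction}

In this section $M$ is one of the following.
\begin{enumerate}[$(a)$]
\item The dual $V'$ of an admissible locally analytic representation $V$ of $G$. It is a coadmissible $D(H,K)$-module, and only finite intervals are allowed.
\item A finitely generated $o\bs H\js$-module with a compatible action of $G$. All intervals are allowed.
\end{enumerate}
Tensor products with $M$ are taken over $D(H,K)$, resp.\ over $o\bs H\js$. Put $M^I_w=D^I_w(H)\otimes M$. If $w$ agrees with $w_r$ on the Lie algebra of $N$, let $\cA^I_w$ be the microlocalisation of $D^I_w(H)$ at a $p$-power of $\Delta$, and put
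\[
\cD^I_w(M)=\cA^I_w\otimes M\ ,
\]
with a good filtration. Let $\iota\colon M\to\cD^I_w(M)$ be the natural map. By $(F3)$, $\cB^I_r(N_H)\iota(M)$ is dense.

Up to bounded isomorphism, $\cD^I_w(M)$ does not depend on $H$. Indeed, let $H'\subseteq H$ be two of our groups. The generators of $H'$ are $p$-powers of those of $H$. As in Lemma \ref{phiring}, the same finite set of monomials is therefore a basis of each of the rings $o\bs H\js$, $D(H,K)$, $\cA^I_w$ over the corresponding ring for $H'$. Unless stated otherwise we take $H=1+p^mM_n(o_F)$.

We abbreviate $\cD^I_r(M)=\cD^I_{w_r}(M)$. The group $N_0\Gamma$ acts diagonally on it, extending the action of its intersection with $H$. By Lemma \ref{phiring} this makes $\cD^I_r(M)$ a $\cB^I_r$-module with a semilinear action of $\Gamma$.

We call $M$ \emph{finite} if $\cD^I_r(M)$ is finitely generated over $\cB^I_r$, or equivalently over $\cB^I_r(N_H)$, for large $(r,I)$. Its filtration is then equivalent to a good filtration over $\cB^I_r(N_H)$. This follows from the open mapping theorem, which applies because a lift of a power of $\Delta$ is a unit that shifts all valuations by the same positive amount.

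\begin{lem}\label{basechange}
The functor $\cD^I_r$ is exact on modules of type $(a)$, and $\cD^{[s,\infty]}_r$ is exact on modules of type $(b)$. If $M$ is finite, then $\cB^{I'}_{r'}\otimes_{\cB^I_r}\cD^I_r(M)\cong\cD^{I'}_{r'}(M)$ for large $(r,I)$ and $(r',I')$ with $r'\geq r$ and $I'\subseteq I$.
\end{lem}
\begin{proof}
Exactness follows from Lemma \ref{flat} and $(F2)$, as $D^{[s,\infty]}_w(H)=o\bs H\js$.

For the base change we vary first $I$ and then $r$, so we may use the same $H$ on both sides. Write $\cA,\cB,\cD$ for $\cA^I_{w_r}$, $\cB^I_r(N_H)$, $\cD^I_r(M)$, and use primes for $(r',I')$. The monomials in the generators of $\overline B\cap H$ are an orthogonal basis of $\cA$ over $\cB$ and of $\cA'$ over $\cB'$, with the same valuations. So bounded $\cB$-linear maps from $\cA$ to a complete filtered $\cB'$-module extend uniquely to bounded $\cB'$-linear maps on $\cA'$. Using a finite presentation of $\cD$ over $\cA$, we see that $\cD\to\cD'$ has the same universal property. As $M$ is finite, so does $\cD\to\cB'\otimes_\cB\cD$. Hence $\cD'=\cB'\otimes_\cB\cD$, and Lemma \ref{phiring} lets us replace $N_H$ by $N_0$.
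\end{proof}

\subsection{The operator $\psi$}

Consider the weight $w'_r(Y)=p\,w_{pr}(t^{-1}Yt)$. It has $c_{ij}=r^{j-i-1}$ for $j>i$ and $c_{ij}=p^{1+i-j}$ for $j\leq i$. So $w'_r\geq w_r$, with equality on the Lie algebra of $N$, and $w'_r$ is invariant under $N'$. The inequality gives a bounded map
\[
\mathrm{res}\colon\cD^{pI}_r(M)\to\cD^{pI}_{w'_r}(M)\ .
\]
If we compute the target with the group $tHt^{-1}$, then transport of structure identifies it with $\cD^I_{pr}(M)$. Let $\psi\colon\cD^{pI}_r(M)\to\cD^I_{pr}(M)$ be the composite. It is continuous and satisfies
\[
\psi(\varphi(a)\,\iota(\xi))=a\,\iota(t^{-1}\xi)\qquad(\xi\in M)
\]
for $a\in\cB^I_{pr}(N_H)$, hence for all $a\in\cB^I_{pr}$ by Lemma \ref{phiring}. By density $\psi(\varphi(a)d)=a\psi(d)$ for all $d$. The map
\[
\Psi\colon\cD^{pI}_r(M)\to\cB^{pI}_r\otimes_\varphi\cD^I_{pr}(M)\ ,\qquad\Psi(d)=\sum_{u\in N_0/N'}u\otimes\psi(u^{-1}d)
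\]
commutes with $N_0\Gamma$ and with $\cB^{pI}_r(N_H)$, so it is $\cB_r^{pI}$-linear. It is natural in $M$ and compatible with base change. To show that it is surjective we need to tell its components apart.

\begin{lem}\label{separate}
Let $u\in N_0\setminus N'$. There are finitely many $Y\in M_n(o_F)$ with $w'_r(u^{-1}Yu)>w'_r(Y)$ such that the symbols of the elements $[\exp(p^mY)]-1$ generate the unit ideal of $\gr\cA^{pI}_{w'_r}$.
\end{lem}
\begin{proof}
The statement depends only on the coset $uN'$. Choose $u$ in its coset so that $u\equiv1\pmod{\varpi_F^l}$ with $l\geq0$ maximal. Then there is an entry with $i<j$ and
\[
\val_F(u_{ij})=l<e(j-i)\ ,
\]
for otherwise $u$ would be congruent modulo $\varpi_F^{l+1}$ to an element of $N'$. If $l=0$, take $j-i$ minimal among the unit entries above the diagonal. For each basis element $y=\zeta\varpi_F^h$ put
\[
Z=y\varpi_F^{-l}E_{j,i+1}\ ,\qquad Y=uZu^{-1}\ .
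\]
Then $w'_r(Z)=\nu(h-l+e(j-i))>\nu(h)$, and $Y-Z\in\varpi_F^hM_n(o_F)$. So all entries of $Y$ off the superdiagonal have weight greater than $\nu(h)$. The entry at $(a,a+1)$ is
\[
y\varpi_F^{-l}\,u_{aj}\,(u^{-1})_{a+1,a+1}\ .
\]
It vanishes unless $i\leq a\leq j$. For $i<a<j$ it is divisible by $\varpi_F^{h+1}$. Indeed, both matrix entries in it are divisible by $\varpi_F^l$, and if $l=0$ then $u_{aj}$ is not a unit. For $a=i$ it is $y\gamma$ with $\gamma\in o_F^\times$, and for $a=j$ it is $y\gamma'$ with $\gamma'\in o_F$. Here $\gamma,\gamma'$ are independent of $y$, and we put $\gamma'=0$ if $j=n$. Thus $w'_r(Y)=\nu(h)$, and by \eqref{linear} the symbol belonging to $Y$ is
\[
\sum_\sigma\sigma(\zeta)\bigl(\sigma(\gamma)x_{i,h,\sigma}+\sigma(\gamma')x_{j,h,\sigma}\bigr)\ .
\]
At a common zero of these forms we have $\sigma(\gamma)x_{i,h,\sigma}+\sigma(\gamma')x_{j,h,\sigma}=0$ for all $\sigma$ and $0\leq h<e$, and then for all $h$ by \eqref{frob}. This forces $\Delta=0$. By \eqref{symbol} and the Nullstellensatz, the matrices $p^nY\in M_n(o_F)$ have the required properties.
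\end{proof}

\begin{pro}\label{surj}
If $M$ is finite, then $\Psi$ is surjective for large $(r,I)$.
\end{pro}
\begin{proof}
Write $\cB=\cB^{pI}_r(N_H)$ and $\cD'=\cD^{pI}_{w'_r}(M)$. The target of $\Psi$ is the direct sum of the spaces $P_u=u\otimes\cD'$ for $u\in N_0/N'$. Each $P_u$ is a finitely generated $\cB$-module, on which $g\in H$ acts through $u^{-1}gu$. In this proof submodules and homomorphisms refer to the joint action of $\cB$ and $H$. The map $\Psi$ is such a homomorphism.

\emph{Step 1.} Each component of $\Psi$ is surjective. Indeed, the image of $\mathrm{res}$ contains $\cB\iota(M)$, so it is dense, and it is closed by $(F1)$.

\emph{Step 2.} Let $u,u'$ lie in different cosets and let $Q$ be a quotient of $P_u$. We claim that every homomorphism $f\colon P_{u'}\to Q$ is zero. After conjugating we may assume that $u'=1$. For $Y$ as in Lemma \ref{separate} put $b_Y=[\exp(p^mY)]-1$. By completeness we can write
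\[
1=\sum_Yb_Ya_Y\ \text{ in }\cA^{pI}_{w'_r}\ ,\qquad v(a_Y)\geq-v(b_Y)\ .
\]
On $P_u$ the element $b_Y$ acts as $u^{-1}b_Yu$. So by \eqref{symbol} there is an $\varepsilon>0$ such that $b_Y$ raises valuations on $P_u$, and hence on $Q$, by at least $v(b_Y)+\varepsilon$. By $(F1)$ there is a $C$ with $v(f(d))\geq v(d)+C$ for all $d$. The identity $f(d)=\sum b_Yf(a_Yd)$ shows that the same inequality holds with $C+\varepsilon$. Iterating, we get $f=0$.

\emph{Step 3.} Suppose that $\Psi$ maps onto the sum $P$ of some of the $P_{u'}$, and let $P_u$ be a further summand. The cokernel of the map to $P\oplus P_u$ is a quotient of $P_u$ by this assumption, and a quotient of $P$ by Step 1. It vanishes by Step 2. The result follows by induction.
\end{proof}

Let $\mathcal{C}$ be the category of admissible locally analytic representations $V$ of $G$ such that $V'$ is finite and $\Psi$ is bijective for large $(r,I)$. For such $V$ put $\varphi(d)=\Psi^{-1}(1\otimes d)$ and $\cD_{rig}(V)=(\cD^I_r(V'))_{r,I}$.

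\begin{thm}\label{functor}
The category $\mathcal{C}$ is closed under subquotients and extensions, and $\cD_{rig}$ is an exact contravariant functor from $\mathcal{C}$ to coherent $(\varphi,\Gamma)$-modules over $\cR$.
\end{thm}
\begin{proof}
Finiteness passes to subquotients and extensions by Lemma \ref{basechange}. On finite modules $\Psi$ is a surjective transformation between exact functors, by Proposition \ref{surj} and Lemma \ref{phiring}. So its kernel is an exact functor, which proves the first assertion. The rest is Lemma \ref{basechange}.
\end{proof}

\section{The case of principal series and Banach space representations}\label{cases}

\subsection{Nilpotent pencils}

Call a matrix \emph{Hessenberg} if it vanishes above the superdiagonal. For such a matrix $A$, let $A^0$ be the matrix with the same superdiagonal and zeros elsewhere.

\begin{lem}\label{pencil}
Let $A,A'$ be Hessenberg matrices over an algebraically closed field, with nonzero superdiagonal entries $x_i,x'_i$. Assume that the polynomials $l_i=x_i+\lambda x'_i$ are pairwise coprime and that $A+\lambda A'$ is nilpotent for all $\lambda$. Then there is a lower unipotent matrix $g$ with $A=gA^0g^{-1}$ and $A'=gA'^0g^{-1}$. Either equation determines $g$.
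\end{lem}
\begin{proof}
Let $m_j(\lambda)$ be the leading principal $j\times j$ minor of $A+\lambda A'$. Solving the first $n-1$ rows shows that the kernel of $A+\lambda A'$, over the field of rational functions, is spanned by the vector $q$ with
\[
q_1=1\ ,\qquad q_{j+1}=(-1)^j\,m_j/(l_1\cdots l_j)\ .
\]
At the root of $l_i$ the matrix is block triangular, with a nilpotent leading block of size $i$. So $l_i$ divides $m_j$ for $i\leq j$. As the $l_i$ are coprime and $\deg m_j\leq j$, the vector $q$ is constant. Hence $Aq=A'q=0$.

Conjugate by the lower unipotent matrix with first column $q$ and the other columns standard. Both matrices stay Hessenberg with the same superdiagonals, and their first columns vanish. Induction applied to the lower right blocks gives $g$. It is unique because the centralisers of $A^0$ and $A'^0$ are upper triangular.
\end{proof}

A geometric point of the spectrum of $\gr D^I_{w_1}(H)$ gives values to the matrices $X_{h,\sigma}$. We say that $M$ has \emph{nilpotent support} if, for $\min I$ large and at every point of the support of $\gr M^I_{w_1}$, the matrix $X_{h,\sigma}+\lambda X_{h+1,\sigma}$ is nilpotent for all $h$, $\sigma$ and $\lambda$. We call a point \emph{Hessenberg} if the $z$-variables vanish at it and $\Delta$ does not.

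\begin{pro}\label{finite}
If $M$ has nilpotent support, then it is finite. If moreover the support contains no Hessenberg point, then $\cD^I_r(M)=0$ for large $(r,I)$.
\end{pro}
\begin{proof}
Only the action of $H$ is used. At a Hessenberg point of the support, Lemma \ref{pencil} applies to each pair $X_{h,\sigma},X_{h+1,\sigma}$, by \eqref{frob} and the definition of $\Delta$. So
\begin{equation}\label{normalform}
X_{h,\sigma}=g_\sigma X^0_{h,\sigma}g_\sigma^{-1}
\end{equation}
with $g_\sigma$ lower unipotent and independent of $h$. By \eqref{frob} and uniqueness, $g_{\sigma^p}=g_\sigma^{(p)}$. Therefore $g_\sigma$ has entries in the finite field $\kappa$. So on the Hessenberg part of the support each entry of $X_{h,\sigma}$ equals one of finitely many $\kappa$-linear forms in the $x_{i,h,\sigma}$. Put
\[
S=\bigl(\gr M^I_{w_1}/(z)\gr M^I_{w_1}\bigr)[1/\Delta]\ .
\]
By the Nullstellensatz every variable satisfies on $S$ a monic equation whose coefficients are polynomials in the superdiagonal variables. Hence $S$ is finitely generated over the ring generated by $\gr K^I$, the superdiagonal variables and the inverse of a power of $\Delta$.

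Filter $M^I_{w_1}$ and $M^I_{w_r}$ using the same generators. The filtered map $D^I_{w_1}(H)\to D^I_{w_r}(H)$ kills the $z$-variables on graded rings and preserves all the others. The image of $\gr M^I_{w_1}$ generates $\gr M^I_{w_r}$. Thus $\gr\cD^I_r(M)=\gr M^I_{w_r}[1/\Delta]$ is generated over the polynomial ring in the $z$-variables by the image of $S$. Both claims follow from $(F1)$.
\end{proof}

\subsection{Principal series}

For a locally $\Qp$-analytic character $\delta\colon T\to K^\times$, let $\Ind(\delta)$ be the space of locally analytic functions $f\colon G\to K$ with $f(gb)=\delta(b)^{-1}f(g)$ for $b\in\overline B$. The group acts by left translation.

\begin{pro}\label{ps}
The representation $\Ind(\delta)$ lies in $\mathcal{C}$, and $\cD_{rig}(\Ind(\delta))\cong\cR(\delta^{-1})$.
\end{pro}
\begin{proof}
Let $\xi_0\in\Ind(\delta)'$ be evaluation at $1$, on which $\overline B$ acts by $\delta^{-1}$. We may assume that $\delta(T\cap H)\subseteq1+po$. As a $D(H,K)$-module, $\Ind(\delta)'$ is the direct sum of the modules $D(H,K)g\xi_0$, where $g\in\GL_n(o_F)$ runs through representatives of the $H$-orbits on $G/\overline B$. Each summand is induced from a character of $H\cap g\overline Bg^{-1}$.

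For $\min I$ large the symbols of the generators of this subgroup kill the graded module of the summand. By \eqref{linear}, on its support the transpose of each $X_{h,\sigma}$ lies in the nilpotent radical of the Lie algebra of $\sigma(g)\overline B\sigma(g)^{-1}$. So the support is nilpotent. At a Hessenberg point, \eqref{normalform} shows that this transpose is conjugate under $N$ to a regular nilpotent lower triangular matrix. A regular nilpotent matrix lies in only one Borel subalgebra, so $\sigma(g)$ is in the big cell, that is, $g\in N_0\overline B$. By Proposition \ref{finite}, the summands supported outside $N_0\overline B/\overline B$ contribute nothing.

The remaining summands are the translates of $D(H,K)\xi_0$ under $N_0/N_H$. The monomials in the elements $[g_\mu]-\delta(g_\mu)^{-1}$, for the generators $g_\mu$ of $\overline B\cap H$, form an orthogonal basis of $\cA^I_{w_r}$ over $\cB^I_r(N_H)$. Hence the microlocalisation of $D(H,K)\xi_0$ is free over $\cB^I_r(N_H)$ on $\iota(\xi_0)$, and $\cD^I_r(\Ind(\delta)')$ is free over $\cB^I_r$ on $\iota(\xi_0)$. Finally, for $u\in N_0\setminus N'$ the distribution $t^{-1}u^{-1}\xi_0$ is supported outside $N_0\overline B/\overline B$. Therefore $\Psi(\iota(\xi_0))=\delta(t)\otimes\iota(\xi_0)$.
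\end{proof}

\subsection{Banach space representations}

Let $\Pi$ be an admissible unitary Banach space representation of $G$ over $K$, with invariant unit ball $\Pi^\circ$. Then $M=\mathrm{Hom}_o(\Pi^\circ,o)$ is a $\varpi$-torsion-free module of type $(b)$, and $(\Pi^{an})'=D(H,K)\otimes_{o\bs H\js}M$ by Theorem 7.1 in \cite{ST}. So $\cD^I_r(M)=\cD^I_r((\Pi^{an})')$ for finite $I$. We call $\Pi$ \emph{$Z(\fg)$-finite} if $\Pi^{an}$ is killed by an ideal of finite codimension in the centre of the enveloping algebra of $\fg\otimes_{\Qp}K$. This holds if $\Pi^{an}$ has an infinitesimal character.

For $n=2$ the following proposition is essentially due to Sorgdrager \cite{So}, and we adapt his argument.

\begin{pro}\label{nilp}
If $\Pi$ is $Z(\fg)$-finite, then $M$ has nilpotent support.
\end{pro}
\begin{proof}
All filtrations are taken with respect to $w_1$. Put $\overline M=M/\varpi M$.

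\emph{Step 1.} We show that $\gr M^I_{w_1}\cong\gr K^I\otimes_\kappa\gr\overline M$ for $\min I$ large. Choose an exact sequence $\overline P_2\to\overline P_1\to\overline P_0\to\overline M\to0$, with the $\overline P_i$ finite filtered free over $\kappa\bs H\js$, which stays exact on graded modules. As $M$ and its syzygies are $\varpi$-torsion-free, it lifts to an exact sequence $P_2\to P_1\to P_0\to M\to0$ over $o\bs H\js$. For $\min I$ large, multiples of $\varpi$ have large valuation, so the lifted maps are filtered and have the same symbols. Hence the graded complex of $D^I_{w_1}(H)\otimes P_\bullet$ is $\gr K^I\otimes_\kappa\gr\overline P_\bullet$. It is exact in degree $1$, so by completeness the map from degree $1$ to degree $0$ is strict. The claim follows.

\emph{Step 2.} Let $\tau\colon F\hookrightarrow K$ lift $\sigma$, and let $E_{ij,\tau}$ be the matrix units of the factor of $\fg\otimes K$ belonging to $\tau$. Then $E_{ij,\tau}=\sum_yyE_{ij}\otimes\tau(y^*)$, where $y^*$ is the basis dual to $y$ for the trace form. We have $(\zeta\varpi_F^h)^*=\zeta^*\eta_h$ with $\val_F(\eta_h)=c-h$ for a constant $c$. This follows from Euler's formula for the dual of a power basis, since the minimal polynomial of $\varpi_F$ over $W(\kappa_F)$ is Eisenstein. In the distribution algebra
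\[
yE_{ij}=p^{-m}\log(1+b)\ ,\qquad b=[\exp(p^myE_{ij})]-1\ .
\]
Let $I=\{s\}$. Each term $b^l/l$ of the logarithm is strictly dominated by $b^{p^a}/p^a$, where $a=\val(l)$, unless $l=p^a$. Collect the terms with $l$ a power of $p$, summing over $\zeta$. We obtain one term for each integer $h\geq em$. Its valuation is
\[
\nu(h)+s(c-h)/e\ ,
\]
and its symbol is $c_h\pi^{a_h}(X_{h,\sigma})_{ij}$. Here $c_h\in\kappa^\times$ and $a_h\in\mathbb{Z}$ do not depend on $i,j$, and the $a_h$ are distinct. Now fix a large $h$ and take $s=e(\nu(h+1)-\nu(h))$. By the strict convexity of $\nu$ the least valuation is attained exactly at $h$ and $h+1$. So the matrix of symbols of the $E_{ij,\tau}$ is
\[
\Theta=c_h\pi^{a_h}X_{h,\sigma}+c_{h+1}\pi^{a_{h+1}}X_{h+1,\sigma}\ .
\]
As $\nu(h)/s$ is bounded, $v(E_{ij,\tau})/s\to-\infty$ when $h\to\infty$.

\emph{Step 3.} Let $f$ be a nonconstant coefficient of the characteristic polynomial on $M_n$. Its symmetrisation in the $E_{ij,\tau}$ is central in $D(H,K)$, and some monic polynomial in it, say of degree $d$, kills $(\Pi^{an})'$ and hence $M^{\{s\}}_{w_1}$. This polynomial is $f^d$, written in ordered monomials, plus fixed terms of lower degree. The coefficients of the latter have valuation at least $-Cs$ for a constant $C$. So for large $h$ they are negligible, and $f(\Theta)^d$ kills $\kappa[\pi^{\pm1}]\otimes\gr\overline M$. Since $a_h\neq a_{h+1}$, the pencil $X_{h,\sigma}+\lambda X_{h+1,\sigma}$ is nilpotent on the support of $\gr\overline M$. By \eqref{frob} this holds for all $h$, and Step 1 concludes the proof.
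\end{proof}

\begin{thm}\label{banach}
Let $\Pi$ be a $Z(\fg)$-finite admissible unitary Banach space representation of $\GL_n(F)$. Then
\[
\cD^\dagger(\Pi^\circ):=\varinjlim_{r,s}\cD^{[s,\infty]}_r(M)
\]
is a finite projective \'etale $(\varphi,\Gamma)$-module over $\cR^{int}$. The representation $\Pi^{an}$ lies in $\mathcal{C}$, and $\cD_{rig}(\Pi^{an})\cong\cR\otimes_{\cR^{int}}\cD^\dagger(\Pi^\circ)$.
\end{thm}
\begin{proof}
By Propositions \ref{nilp} and \ref{finite}, $M$ is finite. So $\Psi$ is surjective and Lemma \ref{basechange} applies. It suffices to show that, for one large pair $(r,s)$, the module $\cD=\cD^{[s,\infty]}_r(M)$ is projective over $\cB=\cB_r^{[s,\infty]}$ and $\Psi$ is injective on it. The other cases follow by base change. Write $\overline\cB_r=\cB^{\{\infty\}}_r=\cB/\varpi$ and $\overline\cD_r=\cD^{\{\infty\}}_r(M)=\cD/\varpi$.

\emph{Step 1.} Let $A=\cB^{\{\infty\},ab}$, let $J$ be the kernel of $\overline\cB_r\to A$, and let $\mathfrak{i}$ be the augmentation ideal of $\kappa\bs N_1\js$. Lift a homogeneous $\kappa$-basis of $\gr A$ to $\overline\cB_r$. By $(F1)$ we get an orthogonal basis over $\kappa\bs N_1\js$, on either side, and $J$ consists of the series with all coefficients in $\mathfrak{i}$. Hence $J=\overline\cB_r\mathfrak{i}=\mathfrak{i}\overline\cB_r$. The elements of $J^l=\overline\cB_r\mathfrak{i}^l$ have coefficients in $\mathfrak{i}^l$, so $\bigcap_lJ^l=0$.

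The kernel $\mathfrak{J}$ of $\cB\to A$ is generated as a left ideal by $\varpi$ and the $b_\mu$ belonging to $N_1$. Therefore the valuation of any given element of $\mathfrak{J}$ tends to infinity as $r$ and $s$ grow.

\emph{Step 2.} The $A$-module $D=A\otimes\cD$ is independent of $(r,s)$, and $\Psi$ induces a surjection $D\to A\otimes_\varphi D$. The ring $A$ is a commutative noetherian domain, and a power of $\varphi$ is the map $a\mapsto a^{|\kappa|}$ on it. Fitting ideals grow under surjections and commute with base change. So every Fitting ideal $\mathfrak{f}$ of $D$ satisfies $\mathfrak{f}\subseteq\mathfrak{f}^{|\kappa|}$, whence $\mathfrak{f}=0$ or $\mathfrak{f}=A$. Thus $D$ is projective. Comparing ranks, we see that $D\to A\otimes_\varphi D$ is bijective.

\emph{Step 3.} Write $D$ as the image of an idempotent matrix over $A$, and lift this to a matrix $\epsilon$ over $\cB$. By Step 1 we can make $\epsilon^2-\epsilon$ as small as we like by increasing $(r,s)$, while $v(\epsilon)$ does not decrease. The iteration $\epsilon\mapsto3\epsilon^2-2\epsilon^3$ then converges to an idempotent lift. We obtain a finite projective $\cB$-module $P$ and a map $\alpha\colon P\to\cD$ which is bijective modulo $\mathfrak{J}$. The cokernel of $\alpha$ equals its product with $\mathfrak{J}$. So a column of generators of it is killed by $1-Q$, for some matrix $Q$ over $\mathfrak{J}$. After increasing $(r,s)$ once more, $1-Q$ is invertible and $\alpha$ is surjective.

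\emph{Step 4.} We show that $\alpha$ is injective. Put $\overline P=P/\varpi$ and fix $l$. For large $a$ we have $\varphi^a(\mathfrak{i})\subseteq\mathfrak{i}^l$, so $\varphi^a\colon\overline\cB_{p^ar}\to\overline\cB_r/J^l$ factors through $A$. Iterating $\Psi$ gives surjections
\[
\overline P/J^l\overline P\longrightarrow\overline\cD_r/J^l\overline\cD_r\longrightarrow(\overline\cB_r/J^l)\otimes_{\varphi^a}\overline\cD_{p^ar}=(\overline\cB_r/J^l)\otimes_{\varphi^a,A}D\ .
\]
By Step 2 the last module is projective over $\overline\cB_r/J^l$, and the composite is bijective modulo the nilpotent ideal $J/J^l$. So the composite is bijective. Hence the kernel of $\overline P\to\overline\cD_r$ lies in $\bigcap_lJ^l\overline P=0$. By the exactness in Lemma \ref{basechange}, $\cD$ has no $\varpi$-torsion. So $\ker\alpha=\varpi\ker\alpha$, and $\ker\alpha=0$ because $P$ is separated. Thus $\cD$ is projective.

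\emph{Step 5.} After increasing $s$, the map $\Psi$ is a surjection between finite projective modules, and it is bijective modulo $\mathfrak{J}$ by Step 2. Its kernel is a finitely generated direct summand which equals its product with $\mathfrak{J}$. As in Step 3, it vanishes after increasing $(r,s)$.
\end{proof}

Note that $\cD^\dagger(\Pi^\circ)/\varpi$ depends only on the smooth representation $\Pi^\circ/\varpi$. On the other hand, we have

\begin{cor}\label{determined}
Let $\Pi_1,\Pi_2$ be as in Theorem \ref{banach}. Every morphism $\Pi_1^{an}\to\Pi_2^{an}$ induces, functorially, a morphism $\cD^\dagger(\Pi_2^\circ)[1/p]\to\cD^\dagger(\Pi_1^\circ)[1/p]$. In particular $\cD^\dagger(\Pi^\circ)[1/p]$ is determined by $\Pi^{an}$.
\end{cor}
\begin{proof}
Apply $\cD_{rig}$, and then Lemma \ref{bounded} with $\lambda=1$.
\end{proof}

\subsection{Slopes and Sen weights}

The first inequality below is of the type known from weak admissibility. For $l=1$ it is a case of Emerton's necessary condition for the existence of an invariant norm \cite{Em}.

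\begin{cor}\label{slopes}
Let $\Pi$ be as in Theorem \ref{banach}.
\begin{enumerate}[$(i)$]
\item If some $\Ind(\delta)$ is a subquotient of $\Pi^{an}$, then $\cD^\dagger(\Pi^\circ)\neq0$. If it is a subrepresentation, then $\cR(\delta^{-1})$ is a quotient of $\cR\otimes\cD^\dagger(\Pi^\circ)$.
\item If a closed subrepresentation $V\subseteq\Pi^{an}$ is a successive extension of $\Ind(\delta_1),\dots,\Ind(\delta_l)$, then $\sum_j\val(\delta_j(t))\geq0$.
\item If $\Ind(\delta)$ is a quotient of $\Pi^{an}$, then $\val(\delta(t))\leq0$.
\end{enumerate}
\end{cor}
\begin{proof}
Part $(i)$ follows from exactness and Proposition \ref{ps}. In $(ii)$, $\cD_{rig}(V)$ is a quotient of $\cD_{rig}(\Pi^{an})$ and a successive extension of the free modules $\cR(\delta_j^{-1})$. Extend scalars to $\cR^{ab}$ and take the $l$-th exterior power. We get a surjection $f$ from an \'etale module onto $\cR^{ab}$ with $f\varphi=\lambda\varphi f$, where $\lambda=\prod\delta_j(t)^{-1}$. So $\val(\lambda)\leq0$ by Lemma \ref{bounded}. In $(iii)$ we get an injection $f\colon\cR\to\cR\otimes\cD^\dagger(\Pi^\circ)$ with $f\varphi=\delta(t)\varphi f$, and the same lemma applies.
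\end{proof}

Let $V$ be in $\mathcal{C}$ and suppose that $V'$ has an infinitesimal character. We describe it by multisets $\{h_{1,\tau},\dots,h_{n,\tau}\}$, one for each $\tau\colon F\hookrightarrow K$. They are normalised so that the highest weight $(\lambda_j)$ corresponds to $\{\lambda_j+n-j\}$. For $1\leq i<n$ let $\ell_{i,\tau}\in\cB^{I,ab}$ be the image of $E_{i,i+1,\tau}$. For $\GL_2(\Qp)$ this is the usual element $\log(1+T)$. The Lie algebra acts on $\cD^I_r(V')$ through $\cA^I_{w_r}$. The element $\nabla_{i,\tau}=E_{11,\tau}+\dots+E_{ii,\tau}$ preserves closed $\Gamma$-stable submodules, so it acts on $D/\ell_{i,\tau}D$, where $D=\cB^{I,ab}\otimes\cD^I_r(V')$. This is the Sen operator in the direction $(i,\tau)$.

\begin{pro}\label{sen}
On $D/\ell_{i,\tau}D$ we have
\[
\prod_{S\subseteq\{1,\dots,n\},\ |S|=i}\Bigl(\nabla_{i,\tau}+\binom i2-\sum_{j\in S}h_{j,\tau}\Bigr)=0\ .
\]
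\end{pro}
\begin{proof}
This is the argument of Casselman and Osborne in degree zero. The centre of the enveloping algebra is central in $\cA^I_{w_r}$, so it acts on $\cD=\cD^I_r(V')$ by the given character. In the factor $\mathfrak{gl}_n$ belonging to $\tau$, let $\mathfrak{l}\oplus\mathfrak{u}$ be the standard parabolic subalgebra of type $(i,n-i)$. The space $\mathfrak{u}$ is spanned by $E_{i,i+1,\tau}$ and by elements of $\mathrm{Lie}(N_1)\otimes K$. Hence $D/\ell_{i,\tau}D$ is a quotient of $\cD/\mathfrak{u}\cD$.

On $\cD/\mathfrak{u}\cD$ the centre acts through the Harish-Chandra homomorphism $Z(\mathfrak{gl}_n)\to Z(\mathfrak{l})$. In the variables $E_{jj,\tau}+j-1$ this is the inclusion of the $S_n$-invariant polynomials in the $S_i\times S_{n-i}$-invariant ones, and $\nabla_{i,\tau}+\binom i2$ is the sum of the first $i$ variables. The monic polynomial whose roots are all the sums of $i$ distinct variables has $S_n$-invariant coefficients. Evaluating these by the infinitesimal character gives the formula.
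\end{proof}

\subsection{Relation with Colmez's functor}

Let $G=\GL_2(\Qp)$. We recall the following from chapter IV of \cite{Co1}. Let $\Sigma$ be a smooth $o$-torsion representation of finite length with a central character, and let $W\subset\Sigma$ be a finite $\GL_2(\Zp)$-stable submodule generating it. Put $\Sigma^+_W=\sum_{a\geq0}o[N_0]t^aW$. Then $\mathbf{D}(\Sigma)=\mathcal{O_E}\otimes_{o\bs N_0\js}(\Sigma^+_W)^\vee$ is independent of $W$. It is an \'etale $(\varphi,\Gamma)$-module on which $\psi$ is induced by $t^{-1}$. The functor $\mathbf{D}$ is exact. It kills finite representations and takes infinite absolutely irreducible ones to irreducible modules.

\begin{pro}\label{colmez}
Let $\Pi$ be as in Theorem \ref{banach}, with a central character and with $\Pi^\circ/\varpi$ of finite length. Then $\mathcal{O_E}\otimes_{\cR^{int}}\cD^\dagger(\Pi^\circ)\cong\varprojlim_l\mathbf{D}(\Pi^\circ/\varpi^l)$.
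\end{pro}
\begin{proof}
Let $\Sigma$ be a subquotient of $\Pi^\circ/\varpi^l$. Then $\Sigma^\vee$ is a subquotient of $M$. As in Theorem \ref{functor}, $\cD(\Sigma)=\cD_r^{[s,\infty]}(\Sigma^\vee)$ is a finitely generated module over $\mathcal{O_E}/\varpi^l$ on which $\Psi$ is bijective. So for $\xi\in\Sigma^\vee$ and $a\geq0$,
\[
\iota(\xi)=\sum_{u\in N_0/t^aN_0t^{-a}}u\,\varphi^a\bigl(\iota(t^{-a}u^{-1}\xi)\bigr)\ .
\]
There is an open $o\bs N_0\js$-submodule of $\cD(\Sigma)$ on which $\varphi^a$ tends to zero uniformly. By continuity it contains $\iota(W^\perp)$ for large $W$. If $\xi$ kills $\Sigma^+_W$, then every $t^{-a}u^{-1}\xi$ lies in $W^\perp$, and so $\iota(\xi)=0$. We obtain a natural surjection $\mathbf{D}(\Sigma)\to\cD(\Sigma)$. It commutes with $\psi$ and $\Gamma$, and hence with $\varphi$.

Both functors are exact and commute with finite extensions of $K$. So it remains to see that $\cD(\Sigma)\neq0$ when $\Sigma$ is infinite and absolutely irreducible. In that case the support of $\gr\Sigma^\vee$ contains a nonzero nilpotent matrix. It is stable under $\GL_2(\mathbb{F}_p)$, so it contains one whose upper right entry $\Delta$ is nonzero. Hence $\gr\cD(\Sigma)\neq0$.
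\end{proof}

\subsection{Towards Galois representations}\label{towards}

We end with what is not proved here. Suppose that $\Pi$ is a Hecke eigenspace attached to an $n$-dimensional Galois representation $\rho$ of $F$. Proposition \ref{sen} and the conjectures of \cite{BHHMS} suggest that the commutative quotient of $\cD^\dagger(\Pi^\circ)$ comes, up to duality, twist and multiplicity, from the external product of $[F:\Qp]$ copies of each of $\rho,\wedge^2\rho,\dots,\wedge^{n-1}\rho$. We prove no statement of this kind beyond $\GL_2(\Qp)$. Nor do we determine the kernel of $\cD_{rig}$, which contains all finite-dimensional representations. Finally, Lemmas \ref{separate} and \ref{pencil} are specific to $\GL_n$, and we make no claim for other reductive groups.

\end{document}
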